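# The cone theorem and Shokurov's toric conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cone theorem, with rational curves of length at most $2\dim X$, for projective log canonical pairs of any dimension over an algebraically closed field of any positive characteristic. We also prove Shokurov's characterization of projective toric varieties over such fields. We do not assume resolution of singularities or $F$-purity.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$. A *pair* $(X,\Delta)$ is a normal variety with an effective $\mathbb R$-divisor such that $K_X+\Delta$ is $\mathbb R$-Cartier. It is *log canonical* (lc) if every prime divisor over $X$ has nonnegative log discrepancy.

Shokurov [Sh] conjectured that toric varieties are characterized by the size of an lc boundary. In characteristic zero, Prokhorov [Pr] derived a weak form of this from the minimal model program and the adjunction conjecture. Brown–McKernan–Svaldi–Zong [BMSZ] proved the conjecture in characteristic zero, and Moraga–Svaldi [MS] proved its relative form. Both proofs use the minimal model program. In characteristic $p$ even the first theorem of that program, the cone theorem, has been open in dimension at least four. We prove it, together with an adjunction inequality and Shokurov's conjecture.

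**Theorem A (cone theorem).** *Let $(X,\Delta)$ be a projective lc pair of dimension $n$. There are countably many rational curves $\Gamma_j\subset X$ with $0<-(K_X+\Delta)\cdot\Gamma_j\le 2n$ such that*
$$\overline{NE}(X)=\overline{NE}(X)_{K_X+\Delta\ge0}+\sum_j\mathbb R_{\ge0}[\Gamma_j].$$
*For each ample $\mathbb R$-divisor $A$, only finitely many of these rays are $(K_X+\Delta+A)$-negative.*

In particular, if $-(K_X+\Delta)$ is ample, then $\overline{NE}(X)$ is rational polyhedral. If $X$ contains no rational curve, then $K_X+\Delta$ is nef.

**Theorem B (inseparable subadjunction).** *Let $(X,\Delta)$ be a projective pair, $H$ an ample Cartier divisor, and $V\subset X$ a subvariety of dimension $d\ge1$. Assume that $(X,\Delta)$ is lc near the generic point of $V$. Assume also that $V$ is an irreducible component of the stable base locus of a $\mathbb Q$-Cartier divisor $D$ with $D\cdot H^{d-1}\cdot V\le0$. Then*
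$$\inf_{\pi\colon W\to V}\frac{K_W\cdot\pi^*H^{d-1}}{\deg\pi}\le (K_X+\Delta)\cdot H^{d-1}\cdot V,$$
*where $W$ runs over the normalizations of $V$ in finite purely inseparable extensions of $k(V)$.*

**Theorem C (Shokurov's conjecture).** *Let $(X,\Delta=\sum d_iD_i)$ be a projective lc pair of dimension $n\geq 1$ with $-(K_X+\Delta)$ nef, where the $D_i$ are distinct prime divisors. Let $\sigma$ be the rank of the group of Weil divisors modulo algebraic equivalence. Then $\sum d_i\le n+\sigma$. If $\sum d_i>n+\sigma-1$, then $X$ is toric, for a torus action that preserves $\lfloor\Delta\rfloor$.*

We do not prove the contraction theorem, and we do not treat relative versions.

**Previous results.** The cone theorem is due to Mori for smooth varieties. In characteristic zero it is due to Kawamata, Kollár, Reid and Shokurov for klt pairs, and to Ambro and Fujino for lc pairs; see [KM, Fu]. For general singular pairs in characteristic $p$, the best results I know are the following.

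- It holds in dimension at most three, by work starting with Keel [Ke]; see [BW] and the references in [Wa].
- Waldron [Wa] proved it for $\mathbb Q$-factorial lc fourfolds with $p>5$ and $K_X+\Delta$ numerically equivalent to an effective divisor, assuming log resolutions exist.
- In any dimension, Cascini–Tanaka–Xu [CTX] treated rays whose supporting divisor is not big, as did McKernan independently. They also proved rationality of the nef threshold for strongly $F$-regular pairs.

**Method.** The Frobenius trace of an lc pair need not be surjective, which blocks the usual trace arguments. In §2 we show that log canonicity still constrains the trace at every real valuation. In §3 we turn a trace estimate for a filtration into an estimate at one valuation. In §4 we bound the slopes of Frobenius direct images by the canonical degrees of purely inseparable covers. Theorems B, A and C are proved in §§5, 6 and 7.

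The data in Theorems B and C are defined over a countable algebraically closed subfield. The hypotheses descend to it, $\sigma$ does not increase, and the conclusions survive extension of the ground field. So **in proving Theorems B and C we assume that $k$ is countable.**

## 2. Log canonicity at arbitrary valuations

Valuations are real-valued and trivial on $k$. Let $K\supset k$ be a field and $q=p^e>1$. An additive map $\psi\colon K\to K$ is *$q^{-1}$-linear* if $\psi(g^qf)=g\psi(f)$. For $\psi\ne0$ and a valuation $v$, put
$$a(\psi,v)=\frac1{q-1}\sup\{v(f):\psi(f)=1\}\in\mathbb R\cup\{\infty\}.$$
Thus $a(\psi,v)\le c$ if and only if
$$q\,v(\psi f)\ge v(f)-(q-1)c\quad\text{for all }f.\tag{1}$$
If $\psi(f)=1$, then $\psi^l(f^{(q^l-1)/(q-1)})=1$. Together with (1), this gives
$$a(\psi^l,v)=a(\psi,v),\qquad a(\psi(g\,\cdot),v)=a(\psi,v)-\frac{v(g)}{q-1}.\tag{2}$$

Now let $K=k(X)$ with $\dim X=n$. Fix a nonzero rational $n$-form $\omega$ and put $K_X=\operatorname{div}\omega$. Set $\phi_\omega(f)=\mathsf C(f\omega)/\omega$, where $\mathsf C$ is the Cartier operator. We use these standard facts.

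- The map $\phi_\omega^e$ sends $\mathcal O_X((1-p^e)K_X)$ into $\mathcal O_X$.
- Every $p^{-1}$-linear map $K\to K$ has the form $\phi_\omega(g\,\cdot)$.
- We have $\phi_{g\omega}=\phi_\omega(g^{1-p}\,\cdot)$, so $a(\phi_{g\omega},v)=a(\phi_\omega,v)+v(g)$.
- For a $p$-basis $x_1,\dots,x_n$ and $\omega_x=\bigwedge dx_i/x_i$, we have $\phi_{\omega_x}\big(\sum_{0\le I_i<p}c_I^px^I\big)=c_0$.

Let $E$ be a prime divisor over $X$. Choose a uniformizer $x_1$ and units $x_2,\dots,x_n$ whose residues form a $p$-basis of $k(E)$. Then $a(\phi_{\omega_x},\operatorname{ord}_E)=0$, and hence $a(\phi_\omega,\operatorname{ord}_E)=1+\operatorname{ord}_E\omega$. So $a(\phi_\omega,v)-v(K_X+\Delta)$ is the usual log discrepancy when $v$ is divisorial. This observation is due to Cascini–Mustață–Schwede. Canton [Ca] extended it to all valuations, and compared it with the usual theory assuming log resolutions. We need the following unconditional statement.

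**Theorem 2.1.** *Suppose $v$ has a centre on $X$ and $(X,\Delta)$ is lc near the generic point of this centre. Then $a(\phi_\omega,v)\ge v(K_X+\Delta)$.*

*Proof.* We may assume that $v$ is nontrivial and $a(\phi_\omega,v)<\infty$. Shrink $X$ so that it is affine and lc, $v\ge0$ on $\mathcal O(X)$, and $K_X+\Delta=\sum b_i\operatorname{div}g_i$. Fix a rational $\varepsilon>0$.

*Step 1: an almost orthogonal $p$-basis.* By (1), every $K^p$-linear functional on $K$ is continuous for $v$. So every field $K_0$ with $K^p\subset K_0\subsetneq K$ is closed. Given $\delta>0$, we can therefore choose $x\in K\setminus K_0$ with $v(x-b)\le v(x)+\delta$ for all $b$ in the completion $\widehat K_0$.

Work in an algebraic closure of $\widehat K_0$. Let $\beta$ have degree less than $p$ over $\widehat K_0$, and let $b\in\widehat K_0$ be the average of its conjugates. Automorphisms over $\widehat K_0$ are isometries, and they fix $x$ because $x^p\in K_0$. Thus $v(x-\beta)\le v(x-b)\le v(x)+\delta$, and so
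$$v(x-\beta)\le\min\{v(x),v(\beta)\}+\delta.$$
Factor a polynomial of degree less than $p$ into linear factors and apply Gauss's lemma. For $c_j\in K_0$ this gives
$$v\Big(\sum_{j<p}c_jx^j\Big)\le\min_j v(c_jx^j)+(p-1)\delta.$$
Apply this $n$ times, starting from $K^p$, with $\delta=\varepsilon/(n(p-1))$. We obtain a $p$-basis $x_1,\dots,x_n$ such that every term of $f=\sum_{I_i<p}c_I^px^I$ has value at least $v(f)-\varepsilon$. By iteration, for every power $q$ of $p$,
$$f=\sum_{I_i<q}c_I^qx^I\quad\Longrightarrow\quad v(c_I^qx^I)\ge v(f)-\varepsilon\,\frac{q-1}{p-1}.\tag{3}$$

The extension $K/k(x_1,\dots,x_n)$ is finite separable. So there is a unique $k$-algebra map
$$\tau\colon K\to K[[T_1,\dots,T_n]],\qquad \tau f=\sum_J\partial_J(f)T^J,$$
with $\partial_0=\mathrm{id}$ and $\tau x_i=x_i(1+T_i)$. If all $J_i<q$, then $\partial_J$ is $K^q$-linear, and $\partial_Jx^I=\binom IJx^I$. For $J\ne0$ we can take $q\le p|J|$. Then (3) gives
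$$v(\partial_Jf)\ge v(f)-2\varepsilon|J|.\tag{4}$$

*Step 2: nearby valuations.* For a valuation $u$ of $K$, put
$$\tilde u\Big(\sum b_JT^J\Big)=\inf_J\big(u(b_J)+3\varepsilon|J|\big).$$
Give valuations the topology of pointwise convergence. We claim that, for each $f\in K^*$, the equality $\tilde u(\tau f)=u(f)$ holds for all $u$ near $v$.

Choose a polynomial $P$ over $k$ with $P(x,f)=0$ and $b:=\frac{\partial P}{\partial Y}(x,f)\ne0$, where $Y$ is the last variable. Let $y_l$ be the truncation of $\tau f$ in degrees at most $l$, and write
$$P(\tau x,\,y_l+Z)=\sum_jc_jZ^j,\qquad c_j\in K[T].$$
By (4), $y_l\to\tau f$ for $\tilde v$ as $l\to\infty$. Hence the $c_j$ stay bounded, $c_0\to0$, and $c_1\to\tau b$. Also $\tilde v(\tau b-b)>v(b)$. Choosing first $M$ and then $l$ large, we have for $u=v$
$$M>u(f),\qquad \tilde u(y_l-f)>u(f),\qquad \tilde u(c_0/b)>M,$$
$$\tilde u(c_1/b-1)>0,\qquad \tilde u(c_j/b)+(j-1)M>0\quad(j\ge2).$$
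These are finitely many strict inequalities among values of elements of $K$. They persist for $u$ near $v$.

The map $z\mapsto z-b^{-1}\sum c_jz^j$ is a $T$-adic contraction of the ideal $(T_1,\dots,T_n)$, with fixed point $\tau f-y_l$. It preserves the $T$-adically closed subset $\{\tilde u\ge M\}$, which contains $0$. Thus $\tilde u(\tau f-y_l)\ge M$, and the claim follows.

*Step 3: a discrete approximation.* Every neighbourhood of $v$ contains a valuation $u=c\operatorname{ord}_E$ with $c\in\mathbb Q_{>0}$ and $u\ge0$ on $\mathcal O(X)$. To see this, fix $t\ne0$ with $v(t)>0$. Given finitely many $f_i\in K^*$ and a large $N$, choose integers $m_i$ with $m_iv(t)\le Nv(f_i)\le(m_i+1)v(t)$. Take a normal finitely generated subalgebra of $\mathcal O_v$ containing $\mathcal O(X)$, $t$, $f_i^Nt^{-m_i}$ and $t^{m_i+1}f_i^{-N}$. The element $t$ is not a unit in it. Let $E$ be a component of the divisor of $t$, and choose $c$ so that $u(t)$ is close to $v(t)$. Then each $u(f_i)$ is close to $v(f_i)$.

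*Step 4: regularization.* Write $\omega=g\omega_x$. Since $\phi_{\omega_x}(1)=1$, we have $v(g)\le a(\phi_\omega,v)$. Let $S\subset K^*$ be a finite set containing $t$, $g$, the $g_i$, and generators of $\mathcal O(X)$. Choose $u$ as in Step 3, so close to $v$ that Step 2 applies to every $f\in S$.

On the ring $B=\{f\in K:\tilde u(\tau f)>-\infty\}$, put $w=\tilde u\circ\tau$. The infimum is attained, since all values lie in the discrete group $\mathbb Zc+3\mathbb Z\varepsilon$. Comparing the lexicographically first terms that attain it shows that $w$ is a valuation. It extends to $K=\operatorname{Frac}B$ and agrees with $u$ on $S$. In particular, it is nontrivial and has a centre on $X$.

By uniqueness of lifts along separable extensions,
$$\sum_{I,J}\partial_I\partial_J(f)\,T^IT'^J=\sum_L\partial_L(f)\,(T+T'+TT')^L.$$
So $\partial_I\partial_J$ is an $\mathbb F_p$-combination of the $\partial_L$ with $|L|\le|I|+|J|$. Hence $w(\partial_Jf)\ge w(f)-3\varepsilon|J|$ for $f\in B$. Moreover,
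$$\phi_{\omega_x}(f)^p=\sum_{J_i<p}(-1)^{|J|}\partial_Jf,$$
as one checks on the monomials $x^I$. Every element of $K$ has the form $f/h^p$ with $f,h\in B$. Therefore $a(\phi_{\omega_x},w)\le3n\varepsilon$.

It follows that all $K^p$-linear functionals are bounded for $w$. The discrete valuation ring $\mathcal O_w$ is thus finite over $\mathcal O_w^p$, and so free of rank $p^n$. Its residue field $k_w$ satisfies $[k_w:k_w^p]=p^{n-1}$, so it has transcendence degree at least $n-1$ over $k$. By Zariski's lemma [KM, Lemma 2.45], $w$ is divisorial. Log canonicity now gives
$$\sum b_iu(g_i)=w(K_X+\Delta)\le a(\phi_\omega,w)\le u(g)+3n\varepsilon.$$
Letting $u\to v$ gives $v(K_X+\Delta)\le a(\phi_\omega,v)+3n\varepsilon$. Now let $\varepsilon\to0$. ∎

## 3. From filtrations to valuations

An *order function* on a $k$-domain $R$ is a map $\nu\colon R\to[0,\infty]$ with $\nu(0)=\infty$, $\nu(1)=0$, $\nu(f+g)\ge\min\{\nu(f),\nu(g)\}$ and $\nu(fg)\ge\nu(f)+\nu(g)$. A $q^{-1}$-linear map on $R$ extends uniquely to every localization.

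**Proposition 3.1.** *Let $R$ be a countable $k$-domain. Let $\nu$ be an order function with $\nu\le v_0$ for some valuation $v_0$ of $\operatorname{Frac}R$. Let $\psi\colon R\to R$ be nonzero and $q^{-1}$-linear, and let $c\in\mathbb R$. Assume that for all nonzero $f,g\in R$ there is a constant $C$ such that, for all sufficiently large $l$,*
$$\nu\big(\psi^l(rf^ig^j)\big)\ge\frac{i\nu(f)+j\nu(g)-C}{q^l}-c\qquad(r\in R,\ i,j\ge0).\tag{5}$$
*Then for each nonzero $h\in R$ there is a valuation $v$ of $\operatorname{Frac}R$ with*
$$v\ge\nu\text{ on }R,\qquad a(\psi,v)\le c,\qquad v(h)\le v_0(h)+1.$$

*Proof.* Put $\bar\nu(f)=\lim_N\nu(f^N)/N$. This is an order function with $\nu\le\bar\nu\le v_0$. It is *homogeneous*, meaning $\bar\nu(f^N)=N\bar\nu(f)$.

We first show that $\bar\nu$ satisfies (1). Suppose $g=\psi(f)\ne0$. Put $Q=q^l$, $i=(Q-1)/(q-1)$ and $j=Q-i+1$. Then $f^ig^j=(f/g^q)^ig^{2Q}$, so $\psi^l(f^ig^j)=g^2$. Apply (5) to $f^N$ and $g^N$, absorbing the remainders into $r$. Letting $l\to\infty$ and then $N\to\infty$ gives
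$$2\bar\nu(g)\ge\frac1{q-1}\bar\nu(f)+\frac{q-2}{q-1}\bar\nu(g)-c,$$
which is (1).

Let $\mathcal N\subset[0,\infty]^R$ be the compact set of homogeneous order functions $\xi\ge\bar\nu$ satisfying (1). Call $b\in R$ *multiplicative* for $\xi$ if $\xi(bf)=\xi(b)+\xi(f)$ for all $f$. This is automatic when $\xi(b)=\infty$. When $\xi(b)<\infty$, we use a standard device of nonarchimedean spectral theory (cf. [Be, Ch. 1]) and put
$$\xi_b(f)=\lim_N\big(\xi(fb^N)-N\xi(b)\big).$$
The sequence is nondecreasing. The limit lies in $\mathcal N$, where (1) is preserved because $\psi(fb^{qN})=b^N\psi(f)$. The element $b$ is multiplicative for $\xi_b$, and $\xi_b(b)=\xi(b)$. Elements multiplicative for $\xi$ stay multiplicative, with unchanged value.

Start with $\bar\nu$ and apply this along an enumeration of $R$ beginning with a given $f\neq0$. The increasing limit is an element of $\mathcal N$ for which all of $R$ is multiplicative, and its value at $f$ is $\bar\nu(f)$. So the compact set $\Sigma$ of such fully multiplicative elements has the following property:

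(∗) for each $f\ne0$, it contains some $v$ with $v(f)\le v_0(f)$.

It remains to exclude infinite values. By compactness and Zorn's lemma, there is a minimal closed $\Sigma_0\subset\Sigma$ with property (∗). For $b\ne0$, let $U_b=\{v\in\Sigma_0:v(b)<\infty\}$, an open set. Applying (∗) to $bf^N$ gives $v\in U_b$ with $v(f)\le v_0(f)+v_0(b)/N$. So the closure of $U_b$ has property (∗), and $U_b$ is dense by minimality. By Baire's theorem, $\bigcap_{b\neq0}U_b$ meets the nonempty open set $\{v(h)<v_0(h)+1\}$. Any point of the intersection is the required valuation. ∎

## 4. Slopes and purely inseparable covers

Fix a projective variety $V$ of dimension $d\ge1$ and an ample divisor $H$. A *cover* is a finite surjection $\pi\colon W\to V$ from a normal variety. For a coherent sheaf $\mathcal E$ on $W$, put
$$\deg\mathcal E=\frac{c_1(\mathcal E/\text{torsion})\cdot\pi^*H^{d-1}}{\deg\pi}.$$
This is unchanged by pullback to further covers. We write $F$ for the absolute Frobenius.

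We use two theorems from [La, Theorems 2.7 and 6.1], the second going back to Ramanan–Ramanathan.

- After a sufficiently high Frobenius pullback, the Harder–Narasimhan factors of a torsion-free sheaf are strongly semistable.
- Tensor products of strongly semistable sheaves are strongly semistable, modulo torsion.

They are stated there for nef polarizations on smooth projective varieties. The normal case follows by taking a generically étale alteration [dJ], since separable pullback preserves Harder–Narasimhan filtrations by Galois descent.

Thus a sheaf of rank $r>0$ has *strong slopes* $\mu_1\ge\dots\ge\mu_r$. They are realized by a filtration on a purely inseparable cover and are invariant under all covers. Write $\mu^+=\mu_1$ and $\mu^-=\mu_r$, with $\mu^-=\infty$ and $\mu^+=-\infty$ in rank zero. For sheaves on $V$, first pull back to the normalization. We have the following rules, in which maps on a normal variety need only be defined outside codimension two.

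- $\mu^-(\mathcal E\otimes\mathcal F)=\mu^-(\mathcal E)+\mu^-(\mathcal F)$, $\ \mu^-(\mathcal E^\vee)=-\mu^+(\mathcal E)$, and $\mu^-(F^*\mathcal E)=p\mu^-(\mathcal E)$.
- A generically nonzero map $\mathcal E\to\mathcal F$ gives $\mu^-(\mathcal E)\le\mu^+(\mathcal F)$. A generically surjective one gives $\mu^-(\mathcal E)\le\mu^-(\mathcal F)$.
- If $\mathcal E'\to\mathcal E\to\mathcal E''\to0$ is exact, then $\mu^-(\mathcal E)\ge\min\{\mu^-(\mathcal E'),\mu^-(\mathcal E'')\}$.

**Lemma 4.1.** *Let $\pi\colon W'\to W$ be a purely inseparable map of covers, of degree greater than one, with $\mu^-(\Omega_{W'/W})\ge\delta>0$. Then $\mu^-(\pi_*\mathcal G)\ge\mu^-(\mathcal G)$ for all coherent $\mathcal G$, and $\deg K_{W'}\le\deg K_W-\delta$.*

*Proof.* The diagonal ideal $\mathcal I\subset\mathcal O_{W'}\otimes_{\mathcal O_W}\mathcal O_{W'}$ is nilpotent. Its powers filter $\pi^*\pi_*\mathcal G$, and the factors are quotients of $\Omega_{W'/W}^{\otimes j}\otimes\mathcal G$. This proves the first assertion. It also shows $\mu^-(\mathcal I)\ge\delta$, so the slope $\mu$ of $\pi_*\mathcal O_{W'}$ is at least $\delta/2$. Taking slopes in $\pi_*\omega_{W'}=\mathcal Hom(\pi_*\mathcal O_{W'},\omega_W)$ gives $\deg K_{W'}+\mu=\deg K_W-\mu$. ∎

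The foliation argument in the next lemma goes back to Miyaoka and Ekedahl. Covers of this kind are also used in [GF], for globally $F$-regular varieties.

**Lemma 4.2.** *If $\mu^+(\Omega_W)\ge(2p)^d\delta>0$, then there is a map $W'\to W$ as in Lemma 4.1.*

*Proof.* Let $\mu_1\ge\dots\ge\mu_d$ be the strong slopes of $\Omega_W$. Let $r$ be the first index such that $r=d$ or $\mu_{r+1}\le\mu_r/(2p)$. Then $\theta:=\mu_r\ge2p\delta$.

Put $K=k(W)$. The rank $r$ step of the strong filtration defines a point of the Grassmannian of $\Omega_K$. Its residue field $K_1$ is finite and purely inseparable over $K$. On the normalization $W_1$ of $W$ in $K_1$, outside codimension two, we get an exact sequence of bundles
$$0\to\mathcal N\to\Omega_W|_{W_1}\to\mathcal Q\to0,\qquad\mu^-(\mathcal N)=\theta,\quad\mu^+(\mathcal Q)\le\frac\theta{2p}.$$

Suppose $K_1\ne K$. The classifying map from $W_1$ to the Grassmann bundle is birational onto its image. Its differential $\mathcal N\otimes\mathcal Q^\vee\to\Omega_{W_1/W}$ is therefore generically surjective. So $\mu^-(\Omega_{W_1/W})\ge\theta-\theta/(2p)\ge\delta$, and we take $W'=W_1$.

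Suppose $K_1=K$, and put $\mathcal F=\mathcal Q^\vee\subset T_W$. Then $\mu^-(\mathcal F)\ge-\theta/(2p)$ and $\mu^+(T_W/\mathcal F)=-\theta$. So the bracket $\mathcal F^{\otimes2}\to T_W/\mathcal F$ vanishes, and then so does the $p$-th power map $F^*\mathcal F\to T_W/\mathcal F$. Thus $\mathcal F$ is a foliation, possibly zero.

By the correspondence between foliations and height one quotients [Ek, Proposition 2.4], its field of constants $K^{\mathcal F}$ has degree $p^r$ over $K^p$. Where $W$ is smooth and $\mathcal F$ is a subbundle, $\mathcal N$ is generated by the differentials of regular functions in $K^{\mathcal F}$. Let $\pi\colon W'\to W$ be the normalization in $(K^{\mathcal F})^{1/p}$. The rule $1\otimes dg\mapsto d_W(g^p)$ defines a map
$$F^*\Omega_{W'/W}\to\pi^*\mathcal N.$$
It is surjective outside codimension two, and both sides have rank $r$. Hence $\mu^-(\Omega_{W'/W})=\theta/p\ge\delta$. ∎

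**Proposition 4.3.** *Suppose $\kappa:=\inf\deg K_W>-\infty$, the infimum being over purely inseparable covers of $V$, including the normalization. For every $\varepsilon>0$ there is a constant $C$ such that, for all $e$ and all coherent $\mathcal E$ on $V$,*
$$\mu^-(F^e_*\mathcal E)\ge\frac{\mu^-(\mathcal E)-C}{p^e}+\kappa-\varepsilon.\tag{6}$$

*Proof.* Start with the normalization of $V$ and apply Lemma 4.2 repeatedly, with $(2p)^d\delta=\varepsilon/d$. Each step lowers the canonical degree by at least $\delta$, so the process stops. We obtain a purely inseparable cover $\pi\colon W\to V$ such that
$$\mu^+(\Omega_W)<\varepsilon/d,\qquad \mu^-(\pi_*\mathcal G)\ge\mu^-(\mathcal G)\quad\text{for all }\mathcal G.$$
Let $\kappa'\le0$ be the sum of the negative strong slopes of $\Omega_W$. Then $\kappa'\ge\deg K_W-\varepsilon\ge\kappa-\varepsilon$.

For a bundle $\mathcal V$, let $T^\bullet\mathcal V$ be its symmetric algebra modulo the $p$-th powers of sections of $\mathcal V$. On the smooth locus of $W$, the diagonal filtration of $F^*F_*\mathcal G$ has factors $\mathcal G\otimes T^j\Omega_W$ (cf. [Su]). Pass to a cover on which $\Omega_W$ has strongly semistable Harder–Narasimhan factors $\mathcal V_s$. There $T^\bullet\Omega_W$ has a filtration with associated graded $\bigotimes_sT^\bullet\mathcal V_s$. The sheaf $T^j\mathcal V_s$ is a quotient of $\mathcal V_s^{\otimes j}$ and vanishes for $j>(p-1)\operatorname{rk}\mathcal V_s$. Hence
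$$p\,\mu^-(F_*\mathcal G)\ge\mu^-(\mathcal G)+(p-1)\kappa'.$$
Iterating gives $\mu^-(F^e_*\mathcal G)\ge p^{-e}\mu^-(\mathcal G)+\kappa'$.

Finally, fix a nonzero map $\pi_*\mathcal O_W(-bH)\to\mathcal O_V$ for some $b$. It induces a generically surjective map $\pi_*F^e_*\pi^*(\mathcal E(-bH))\to F^e_*\mathcal E$. This proves (6) with $C=b\deg H$. ∎

## 5. Proof of Theorem B

If $V=X$, take $W=X$. So assume $V\ne X$ and $\kappa>-\infty$. We must prove $\kappa\le\deg(K_X+\Delta)$, with degrees computed on $V$. The argument is in the spirit of the self-improving estimates of Popa–Schnell [PS].

Let $\eta$ be the generic point of $V$ and $\mathcal I$ its ideal sheaf. For coherent $\mathcal E$ on $X$, write $\mu^-(\mathcal E)=\mu^-(\mathcal E\otimes\mathcal O_V)$. This is $\infty$ exactly when $\mathcal E_\eta=0$.

*Step 1: (6) holds for all coherent sheaves on $X$, after enlarging $C$.* Let $\mathfrak c$ be the base ideal of $|bD|$ for $b$ sufficiently divisible. It is a quotient of a sum of copies of $\mathcal O_X(-bD)$, so $\mu^-(\mathfrak c)\ge0$. We have $\mathfrak c\subset\mathcal I$, and $\mathcal I_\eta^N\subset\mathfrak c_\eta$ for some $N$.

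Given $e$, we have $\mathfrak c^l\subset\mathcal I^{[p^e]}$ for large $l$. Then $F^e_*\mathcal E$ and $F^e_*(\mathcal E/\mathfrak c^l\mathcal E)$ have the same restriction to $V$. Filter $\mathcal E/\mathfrak c^l\mathcal E$ by the images of
$$\mathcal I^i\mathfrak c^j\mathcal E+\mathfrak c^{j+1}\mathcal E\qquad(0\le i\le N,\ 0\le j<l).$$
Each factor either vanishes at $\eta$, or is an $\mathcal O_V$-module quotient of $\mathcal I^{\otimes i}\otimes\mathfrak c^{\otimes j}\otimes\mathcal E$ with $i<N$. In the second case its $\mu^-$ is at least $\mu^-(\mathcal E)-N|\mu^-(\mathcal I)|$. Now apply Proposition 4.3 to the factors and use the exactness of $F^e_*$.

*Step 2: an order function.* On $R=\mathcal O_{X,\eta}$ define
$$\nu(f)=\sup\{\mu^-(\mathfrak b):\mathfrak b\subset\mathcal O_X\text{ an ideal sheaf},\ f\in\mathfrak b_\eta\}.$$
Taking $\mathfrak b=\mathcal O_X$ shows $\nu\ge0$. Sums and products of ideals give the two inequalities required of an order function. We show that $\nu$ is bounded above by a valuation, which also gives $\nu(1)=0$.

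Apply [dJ] to the blowup of $V$. This gives a smooth projective alteration $Y\to X$ with a prime divisor $E$ mapping onto $V$. Choose a very ample $M$ on $E$ with an injection $\mathcal O_E(-E)\to\mathcal O_E(M)$, and put $s=\dim E-d$.

Let $\mathfrak b\ne0$ and $j=\operatorname{ord}_E\mathfrak b$. The pullback of $\mathfrak b$ to $E$ has a generically nonzero map to $\mathcal O_E(jM)$. Intersect $s$ general members of $|M|$. Some component $V'$ of the intersection dominates $V$ and is generically finite over it, and the map is generically nonzero on $V'$. The normalization of $V'$ agrees with a cover of $V$ away from a subset of codimension two in $V$. Hence
$$\mu^-(\mathfrak b)\le j\,\frac{M\cdot H^{d-1}\cdot V'}{\deg(V'/V)}\le j\,(M^{s+1}\cdot H^{d-1}).$$
So $\nu\le v_0:=(M^{s+1}\cdot H^{d-1})\operatorname{ord}_E$.

*Step 3: the trace.* Write $K_X+\Delta=\sum b_iG_i$ with $b_i\in\mathbb R$ and $G_i$ effective Cartier divisors. Let $g_i\in R$ be local equations, and put $h=\prod g_i$. Given $\varepsilon>0$, choose $b_i'\in\mathbb Z_{(p)}\cap[b_i,b_i+\varepsilon]$. Choose $q=p^e>1$ with all $(q-1)b_i'\in\mathbb Z$. Put
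$$G=\sum b_i'G_i\ge K_X,\qquad\psi(f)=\phi_\omega^e\Big(f\prod g_i^{(q-1)b_i'}\Big).$$
For $Q=q^l$, the map $\psi^l$ is the stalk at $\eta$ of
$$\phi_\omega^{el}\colon F_*^{el}\mathcal O_X((1-Q)G)\to\mathcal O_X.$$
Let $\mathfrak b'$ be the image of $F_*^{el}\big(\mathfrak b\otimes\mathcal O_X((1-Q)G)\big)$. By Step 1,
$$\mu^-(\mathfrak b')\ge\frac{\mu^-(\mathfrak b)+\deg G-C}{Q}-c,\qquad c:=\deg G-\kappa+\varepsilon.$$
Thus $\nu(\psi^lf)\ge(\nu(f)+\deg G-C)/Q-c$ for all $f\in R$, which implies (5).

Proposition 3.1 gives a valuation $v\ge0$ on $R$ with $a(\psi,v)\le c$ and $v(h)\le v_0(h)+1$. Its centre contains $V$, so Theorem 2.1 applies. Using (2),
$$c\ge a(\phi_\omega,v)-\sum b_i'v(g_i)\ge-\varepsilon v(h)\ge-\varepsilon\,(v_0(h)+1).$$
Neither $h$ nor $v_0$ depends on $\varepsilon$. Letting $\varepsilon\to0$ gives $\deg(K_X+\Delta)\ge\kappa$. ∎

## 6. Proof of Theorem A

We use two published theorems, both valid in every characteristic.

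- **Nakamaye's theorem, in Birkar's form** [Bi]. For a nef $\mathbb R$-Cartier divisor $L$ on a projective variety, the augmented base locus $\mathbf B_+(L)$ is the union of the positive-dimensional subvarieties on which $L$ is not big.
- **Miyaoka–Mori bend and break** [Ko, II.5.8]. Let $W$ be a projective variety, $M$ a nef $\mathbb R$-divisor, and $B$ a curve in the smooth locus with $K_W\cdot B<0$. Then $W$ contains a rational curve $\Gamma$ with $M\cdot\Gamma\le2\dim W\cdot\frac{M\cdot B}{-K_W\cdot B}$.

**Proposition 6.1.** *Let $(X,\Delta)$ be a projective lc pair of dimension $n$, and let $A$ be an ample $\mathbb R$-divisor. Suppose $L=K_X+\Delta+A$ is nef but not ample. Then there is a rational curve $\Gamma$ with $L\cdot\Gamma=0$ and $A\cdot\Gamma\le2n$.*

*Proof.* The set $\mathbf B_+(L)$ is nonempty. It is the stable base locus of a $\mathbb Q$-Cartier divisor $D=L-A'$ with $A'$ ample. Let $V$ be an irreducible component of it, of dimension $d$.

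By Nakamaye's theorem, $d\ge1$. Moreover $L^d\cdot V=0$. Otherwise $L|_V$ would be big, and hence big on every subvariety of $V$ through a general point, contradicting that theorem.

Expanding in $t$, and using that $L$ is nef with $L^d\cdot V=0$, we get
$$\lim_{t\to0^+}\frac{L\cdot(L+tA)^{d-1}\cdot V}{A\cdot(L+tA)^{d-1}\cdot V}=0.$$
So for each $\varepsilon>0$ there is an ample Cartier divisor $H$ with $L\cdot H^{d-1}\cdot V\le\varepsilon A\cdot H^{d-1}\cdot V$. For small $\varepsilon$ the divisor $A'-\varepsilon A$ is ample, and hence $D\cdot H^{d-1}\cdot V\le0$. Theorem B then gives a cover $\pi\colon W\to V$ with
$$-K_W\cdot\pi^*H^{d-1}\ge(1-2\varepsilon)\,\pi^*A\cdot\pi^*H^{d-1}.$$

A general complete intersection curve for a multiple of $\pi^*H$ lies in the smooth locus of $W$. Apply bend and break with $M=\pi^*(A+\varepsilon^{-1/2}L)$, and take the image in $X$. We get a rational curve $\Gamma_\varepsilon$ with
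$$(A+\varepsilon^{-1/2}L)\cdot\Gamma_\varepsilon\le2d\,\frac{1+\varepsilon^{1/2}}{1-2\varepsilon}.$$
Curves of bounded $A$-degree have finitely many numerical classes. So one class occurs for arbitrarily small $\varepsilon$. It satisfies $L\cdot\Gamma=0$ and $A\cdot\Gamma\le2d$. ∎

*Proof of Theorem A.* Choose one curve $\Gamma_j$ in each numerical class of rational curves with $0<-(K_X+\Delta)\cdot\Gamma\le2n$. If $(K_X+\Delta+A)\cdot\Gamma_j<0$, then $A\cdot\Gamma_j<2n$. This proves the finiteness assertion.

Let $\mathcal C$ be the right side of the claimed equality, and suppose $\overline{\mathcal C}\ne\overline{NE}(X)$. Take a non-nef divisor that is nonnegative on $\overline{\mathcal C}$, and add the least multiple of an ample divisor that makes it nef. The result $L$ is nef, not ample, and positive on $\overline{\mathcal C}\setminus\{0\}$. On a compact slice of $\overline{NE}(X)$, the divisor $K_X+\Delta$ is negative wherever $L$ vanishes. By Kleiman's criterion, $sL-(K_X+\Delta)$ is ample for large $s$. Proposition 6.1 now gives some $\Gamma_j$ with $L\cdot\Gamma_j=0$, a contradiction. So $\overline{\mathcal C}=\overline{NE}(X)$.

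For ample $A$, consider the sum of $\overline{NE}(X)_{K_X+\Delta+A\ge0}$ and the finitely many $(K_X+\Delta+A)$-negative rays $\mathbb R_{\ge0}[\Gamma_j]$. It is closed and contains $\mathcal C$, so it equals $\overline{NE}(X)$. Taking $A$ small shows that every $(K_X+\Delta)$-negative extremal ray is spanned by some $\Gamma_j$. Since $\overline{NE}(X)$ is the sum of its extremal rays, it equals $\mathcal C$. ∎

## 7. Proof of Theorem C

Put $m=n+\sigma$. We may assume $\sum d_i>m-1$. As in [BMSZ] we use a Cox ring, but we do not know in advance that it is finitely generated.

Let $\Lambda$ be the group of all Weil divisors on $X$, and put
$$R=\bigoplus_{D\in\Lambda}H^0(X,\mathcal O_X(D))\,t^D\subset K[\Lambda],\qquad K=k(X).$$
This is a countable domain. In this section, "homogeneous" refers to the $\Lambda$-grading. Fix an ample Cartier divisor $H$, and give $ft^D$ the degree $D\cdot H^{n-1}$. Write $R=R_0\oplus\mathfrak m$ for the parts of zero and positive degree. Nonzero homogeneous elements of $R_0$ are units, so graded $R_0$-modules are free. The least degree of a homogeneous component defines a valuation $v_0$.

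Define a $p^{-1}$-linear map $\psi_0\colon R\to R$ by
$$\psi_0\big(ft^{pD+(1-p)K_X}\big)=\phi_\omega(f)\,t^D,$$
and by zero on the other homogeneous components.

**Lemma 7.1.** *Every valuation $v\ge0$ on $R$ satisfies $a(\psi_0,v)\ge\sum d_i\,v(t^{D_i})$.*

*Proof.* Extend $\lambda(D)=v(t^D)$ linearly to $\mathbb R$-divisors. For $\mathbb R$-Cartier $D$, put $\gamma(D)=\lambda(D)-v|_K(D)$. If $D$ is base point free, choose a section $f$ generating it at the centre of $v|_K$. Then $\gamma(D)=v(ft^D)\ge0$. So $\gamma\ge0$ on ample $\mathbb R$-divisors, and hence on nef ones.

If $\phi_\omega(f)=1$, then $\psi_0(ft^{(1-p)K_X})=1$. With Theorem 2.1, this gives
$$a(\psi_0,v)\ge a(\phi_\omega,v|_K)-\lambda(K_X)\ge\lambda(\Delta)-\gamma(K_X+\Delta)\ge\lambda(\Delta).\qquad∎$$

Let $U$ be the smooth locus of $X$, and let $\alpha\colon U\to\operatorname{Alb}$ be the Albanese map, universal for rational maps to abelian varieties. The algebraically trivial classes in $\operatorname{Cl}(X)$ form the divisible group $\alpha^*\operatorname{Pic}^0(\operatorname{Alb})$ [Lg, Ch. VI, §1].

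By relative Serre vanishing, there is a very ample $\Theta$ on $\operatorname{Alb}$ such that
$$H^0(\Theta+P)\otimes H^0(\Theta-P)\to H^0(2\Theta)$$
is surjective for all $P\in\operatorname{Pic}^0$. Choose $\Theta$ not containing $\alpha(U)$. Let $G$ be the closure of $\alpha^*\Theta$, and put $\beta=t^{2G}\in R$. For every algebraically trivial divisor $P$ on $X$, the element $\beta$ then lies in the ideal generated by the homogeneous piece $R_{G+P}$.

Fix also a subgroup $\Lambda'\cong\mathbb Z^\sigma$ of $\Lambda$ that has full rank modulo algebraic equivalence. The ring $K[\Lambda']$ has transcendence degree $m$ over $k$.

**Lemma 7.2.** *Let $y_1,\dots,y_s\in\mathfrak m$ be nonzero and homogeneous, and let $q$ be a power of $p$. There is a constant $C$ with the following property. For every large power $Q$ of $p$ and every $I$ with all $I_i<Q$, the element $\beta^{Q/q}y^I$ lies in the ideal generated by the monomials $y^J$ that involve at most $m$ variables and have $|J|\ge|I|-C$.*

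*Proof.* Fix a power $N\ge sq$ of $p$, and say $y_i\in R_{B_i}$. By divisibility, there are algebraically trivial $P_i$ such that a positive multiple of $NB_i+G+P_i$ is linearly equivalent to an element of $\Lambda'$.

For each $i$, write $\beta$ as an $R$-combination of nonzero elements of $R_{G+P_i}$. Raise these expressions to the power $Q/N$ and multiply them. This shows that $\beta^{Q/q}$ lies in the ideal generated by elements $(g_1\cdots g_s)^{Q/N}$. Here $g_i\in R_{G+P_i}$ ranges over a finite set independent of $Q$. Fix one choice and put $z_i=g_iy_i^N$. Then $(g_1\cdots g_s)^{Q/N}y^I$ is a multiple of $z^{\lfloor I/N\rfloor}$.

Up to homogeneous units, powers of the $z_i$ lie in $K[\Lambda']$. So any $m+1$ of the $z_i$ satisfy a nontrivial polynomial relation that is homogeneous in $R$ and has unit coefficients. Fix one relation for each such subset. Order the monomials $z^J$ first by $|J|$ and then lexicographically. Use each relation to replace its smallest monomial by larger ones. This process terminates, because only finitely many monomials have a given degree in $R$.

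It expresses $z^{\lfloor I/N\rfloor}$ through monomials $z^J$ with $|J|\ge|\lfloor I/N\rfloor|$ in which at most $m$ exponents exceed a fixed constant. Dropping the bounded factors and the $g_i$ proves the lemma. ∎

*Step 1: Frobenius splitting.* Fix $c$ with $m-1<c<\sum d_i$. We claim that there is a finitely generated homogeneous ideal $\mathfrak a\subset\mathfrak m$ with
$$\psi_0^e\big(\beta\,\mathfrak a^{\lceil cp^e\rceil}\big)=R\quad\text{for infinitely many }e.\tag{7}$$

Suppose not. The left side is a homogeneous ideal, so for each $\mathfrak a$ it lies in $\mathfrak m$ for all large $e$. Choose $q=p^{e_0}$ with
$$c+\frac{v_0(\beta)+1}{q-1}<\sum d_i.$$
Put $\psi=\psi_0^{e_0}(\beta\,\cdot)$, and let $\nu\le v_0$ be the $\mathfrak m$-adic order. For $Q=q^l$ we have $\psi^l=\psi_0^{e_0l}(\beta^{(Q-1)/(q-1)}\,\cdot)$. The exponent of $\beta$ is at least $Q/q+1$ when $l\ge2$.

Let $\mathfrak a=(y_1,\dots,y_s)$ and let $l$ be large. In $\psi^l(ry^I)$, pull out the $Q$-th powers, apply Lemma 7.2, and pull out the $Q$-th powers again. The result is a sum of terms
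$$y^{J'}\psi_0^{e_0l}(\beta r'y^J),\qquad Q|J'|+|J|\ge|I|-C,\quad|J|<mQ.$$
If $|J|<cQ$, such a term has order at least $(|I|-C)/Q-c$. Otherwise its second factor lies in $\mathfrak m$, and its order is at least $(|I|-C)/Q-(m-1)$, which is larger.

Given nonzero $f,g\in R$, choose $\mathfrak a$ with $f\in\mathfrak a^{\nu(f)}$ and $g\in\mathfrak a^{\nu(g)}$. The estimate just proved gives (5). By Proposition 3.1 with $h=\beta$, and by (2), there is a valuation $v\ge\nu$ with $a(\psi_0,v)<\sum d_i$. Since $v(t^{D_i})\ge1$, this contradicts Lemma 7.1. So (7) holds.

*Step 2: the Albanese map is constant.* By (7), $\psi_0^e(r\beta)=1$ for some $e>0$ and some homogeneous $r$. This gives a map $F^e_*\mathcal O_X(2G)\to\mathcal O_X$ sending $1$ to $1$. Hence there is a surjection
$$\alpha^*\mathcal V\to\mathcal O_U,\qquad\mathcal V=F^e_*\mathcal O_{\operatorname{Alb}}(2\Theta).$$
The cotangent bundle of $\operatorname{Alb}$ is trivial. So the diagonal filtration exhibits $F^{e*}\mathcal V$ as an iterated extension of copies of $\mathcal O(2\Theta)$, and $\mathcal V$ is ample. Thus $\operatorname{Sym}^l\mathcal V\otimes\mathcal O(-\Theta)$ is globally generated for large $l$, and therefore $H^0(X,\mathcal O_X(-G))\ne0$. As $\Theta$ is very ample, $\alpha$ is constant. Algebraic and linear equivalence on $X$ therefore coincide.

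*Step 3: $\mathfrak m/\mathfrak m^2$ has rank at most $m$.* We adapt an argument of Takagi–Watanabe [TW]. Let $\mathfrak b$ be a finitely generated homogeneous ideal with $\mathfrak a\subset\mathfrak b\subset\mathfrak m$. By Step 2, a power of each homogeneous element lies in $K[\Lambda']$ up to a unit. So any $m+1$ homogeneous generators of $\mathfrak b$ are algebraically dependent over $R_0$.

Work in the local ring $R_{\mathfrak m}$. The lowest order parts of these relations show that the fibre ring $\bigoplus_j\mathfrak b^j/\mathfrak m\mathfrak b^j$ has dimension at most $m$. Noether normalization and Nakayama's lemma give an ideal $\mathfrak j\subset\mathfrak b$ with $m$ generators, and a constant $C$, such that $\mathfrak b^{j+C}\subset\mathfrak j^j$ for all $j$. Since $c+1>m$, for $z\in\mathfrak b$ and large $Q=p^e$ we get
$$z^Q\mathfrak a^{\lceil cQ\rceil}\subset\mathfrak j^{mQ}\subset\mathfrak j^{[Q]}.$$
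Applying $\psi_0^e$ and (7) gives $z\in\mathfrak j$. So every such $\mathfrak bR_{\mathfrak m}$ has $m$ generators. The free $R_0$-module $\mathfrak m/\mathfrak m^2$ therefore has rank $m'\le m$.

*Step 4: $X$ is toric.* Lift any homogeneous basis of $\mathfrak m/\mathfrak m^2$. After multiplying by units, the lifts have the form $z_i=t^{T_i}$ with $T_i$ effective. By induction on degree, $R=R_0[z_1,\dots,z_{m'}]$. In particular the $T_i$ generate $\operatorname{Cl}(X)$. So the lattice
$$M=\Big\{u\in\mathbb Z^{m'}:\sum u_iT_i\sim0\Big\}$$
has rank $m'-\sigma\le n$.

Choose a homomorphism $u\mapsto\chi^u\in K^*$ with $\operatorname{div}\chi^u=\sum u_iT_i$. For $D=\sum h_iT_i$, the space $H^0(X,\mathcal O_X(D))$ is spanned by the $\chi^u$ with $u_i\ge-h_i$ for all $i$. Taking $D$ very ample shows that the $\chi^u$ generate $K$. Hence $M$ has rank $n$, we have $m'=m$, and $k[M]$ embeds in $K$.

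The section ring of $D$ is thus a semigroup ring, so $X$ is toric with torus $\operatorname{Spec}k[M]$. The torus preserves all the spaces $H^0(X,\mathcal O_X(jD-T_i))$, so it preserves each $T_i$.

*Step 5: the boundary.* Give $z_i$ a weight $w_i\ge1$. Let $\nu_w(f)$ be the largest $\lambda$ such that $f$ lies in the ideal generated by the monomials in $z$ of weight at least $\lambda$. This is an order function bounded by $(\max w_i)\,v_0$. Since $\psi_0^l(rz^I)\in z^{\lfloor I/p^l\rfloor}R$, condition (5) holds for $\psi_0$ with $c=\sum w_i$. Proposition 3.1 and Lemma 7.1 give
$$\sum d_i\,\nu_w(t^{D_i})\le\sum w_i.\tag{8}$$
Taking all $w_i=1$ proves $\sum d_i\le m$.

Finally, suppose that the elements $t^{D_i}$ with $d_i=1$ are linearly dependent in $\mathfrak m/\mathfrak m^2$. Take a minimal dependent set, with $l+1$ elements, and choose the basis so that $l$ of them are $z_1,\dots,z_l$. The remaining one lies in $(z_1,\dots,z_l)+\mathfrak m^2$. Give $z_1,\dots,z_l$ weight $2$ and the other $z_i$ weight $1$. Then (8) gives $\sum d_i+l+1\le m+l$, contrary to $\sum d_i>m-1$.

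So these elements extend to a homogeneous basis. Applying Step 4 to that basis makes every component of $\lfloor\Delta\rfloor$ torus invariant. ∎
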